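# An optimal transport Morawetz estimate and almost sure scattering for the cubic NLS on $\mathbb R^3\times\mathbb T$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Luo proved almost sure scattering for the defocusing cubic NLS on $\mathbb R^3\times\mathbb T$ when the data are randomized on frequency cubes of side $|(\xi,k)|^{-K}$ with $K$ large. We lower the required $K$ for every $s<1$. For $s$ close to $1$ we remove the narrowing altogether, and we show that $K=1-s$ is the sharp threshold for the nonlinear part to scatter in $H^1$. We also obtain almost sure scattering on $\mathbb R^4$ for non-radial Wiener randomized data below the energy space. The main tool is a Morawetz estimate whose vector field is the Brenier map of the mass density.

## 1. Introduction

We study
$$(i\partial_t+\Delta)u=|u|^2u,\qquad (x,y)\in\mathbb R^3\times Y. \tag{1}$$
Here $Y=\mathbb T$, except in Theorem 3, where $Y=\mathbb R$.

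Let $K\ge0$ be real. For each $k\in\mathbb Z$ take measurable functions $\psi_{jk}:\mathbb R^3\to[0,1]$ with $\sum_j\psi_{jk}=1$ and
$$\operatorname{diam}\operatorname{supp}\psi_{jk}\le C(1+|\xi|+|k|)^{-K}\quad\text{for all }\xi\in\operatorname{supp}\psi_{jk}.$$
With independent standard complex Gaussians $g_{jk}$, a *randomization of order $K$* of $f$ is defined by
$$\widehat{f^\omega}(\xi,k)=\sum_j g_{jk}(\omega)\psi_{jk}(\xi)\widehat f(\xi,k).$$
The standard Wiener randomization has order $0$. Luo's randomization [L] with parameter $K$ has order $K$.

We say that **(S)** holds if (1) has a global solution with $u(0)=f^\omega$ and $u-e^{it\Delta}f^\omega\in C(\mathbb R;H^1)$, and there are $\phi^\pm\in H^1$ with
$$\|u(t)-e^{it\Delta}(f^\omega+\phi^\pm)\|_{H^1}\to0\qquad(t\to\pm\infty).$$

### Previous results

For $s\ge1$, scattering is deterministic, by Zhao [Z] on $\mathbb R^3\times\mathbb T$ and Ryckman–Visan [RV] on $\mathbb R^4$. For $f\in H^s(\mathbb R^3\times\mathbb T)$ with $s<1$, the best result I know is Luo's theorem [L]: (S) holds almost surely for integers
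$$K>\max\{\tfrac{20}3-4s,\ \tfrac23-6s,\ \tfrac83\}.$$

On $\mathbb R^4$, (S) is known for the Wiener randomization of *radial* data. This is due to Killip–Murphy–Visan [KMV] for $s>5/6$ and Dodson–Lührmann–Mendelson [DLM] for $s>1/2$. The known non-radial results need finer randomizations. Spitz [Sp] also randomizes in space and angle, and Shen–Soffer–Wu [SSW] use narrowed cubes.

### New results

**Theorem 1.** Let $s<1$ and $f\in H^s(\mathbb R^3\times\mathbb T)$. Then (S) holds almost surely for every randomization of order
$$K>\max\{2-2s,\ 2-4s\}.$$

This lowers Luo's threshold by at least $8/3$ for every $s<1$. At $s=0$ it replaces $K\ge7$ by $K>2$.

**Theorem 2.** There is an absolute constant $s_0<1$ such that the following hold on $\mathbb R^3\times\mathbb T$ for $s_0<s<1$.

* **(a)** Take any $f\in H^s$ and any randomization of order $K\ge0$, including the Wiener randomization. Almost surely (1) has a global solution $u\in C(\mathbb R;H^s)$ with $u(0)=f^\omega$, and $e^{-it\Delta}u(t)$ converges in $H^s$ as $t\to\pm\infty$.
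* **(b)** If $K>1-s$, then (S) holds almost surely.
* **(c)** If $0\le K<1-s$, there are a randomization of order $K$ and $f\in H^s$ such that almost surely $\sup_{t\ge0}\|u(t)-e^{it\Delta}f^\omega\|_{H^1}=\infty$. Thus (S) fails.

**Theorem 3.** Let $s_0<s<1$ and $f\in H^s(\mathbb R^4)$, with no symmetry or size assumption. Then (S) holds almost surely for the unit-scale Wiener randomization of $f$.

Throughout, a *solution* satisfies Duhamel's formula and, on compact time intervals,
$$u\in L^4_tL^6_xL^\infty_y,\qquad |u|^2u\in L^1_tL^2_{x,y}.$$
Such solutions are unique, by (5) below. Our $s_0$ is close to $1$ and is not optimized. The endpoint $K=1-s$, and the optimal $K$ for $s\le s_0$, are left open.

### Method and credit

The new estimate is
$$\iint\Big(\int_Y|u|^2dy\Big)^{1/3}\Big(\int_Y|u|^4dy\Big)dx\,dt\lesssim\|u(0)\|_2^{2/3}\|u\|^2_{L^\infty H^{3/4}}.$$
It gives polynomial bounds, with power decay in frequency, for $u$ in $L^4_{t,x,y}$.

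It is a quantum analogue of Serre's estimate for compressible fluids [Se], and its one-dimensional counterpart is due to Planchon–Vega [PV]. The quantum pressure has a good sign because of an integrated form of the twice differentiated Monge–Ampère equation. That technique is taken from Kolesnikov [Ko].

The modified energy, the high-low splitting and the perturbation argument follow [KMV, SSW, L]. Letting high frequencies evolve in a low-frequency potential is inspired by Bringmann [B] and Deng–Nahmod–Yue [DNY]. Our correctors are normal forms in the sense of Shatah.

## 2. Preliminaries

Sections 2 and 3 apply to both choices of $Y$. We give $\mathbb T=\mathbb R/2\pi\mathbb Z$ total measure one. Write
$$D=i\partial_t+\Delta,\quad F(u)=|u|^2u,\quad L_uh=2|u|^2h+u^2\bar h,\quad (a,b)=\operatorname{Re}\int a\bar b.$$
Let $\|\cdot\|_{q,r,p}$ be the norm of $L^q_tL^r_xL^p_y$, and put $\|\cdot\|_{q,r}=\|\cdot\|_{q,r,r}$. Set
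$$\|h\|_{S^0}=\|h\|_{\infty,2}+\|h\|_{2,6,2},\qquad \|h\|_{S^1}=\|h\|_{S^0}+\|\nabla h\|_{S^0},\qquad \|h\|_Z=\|h\|_{4,6,\infty}.$$
A function of $(t,x,y)$ is *smooth* if it is $C^1$ in time with values in every $H^j$. We write $h_{\le\lambda}$ and $h_{>\lambda}$ for smooth Littlewood–Paley projections in $(x,y)$.

### Deterministic estimates

The Strichartz estimates on $\mathbb R^3$ [KT] and Plancherel's theorem in $y$ give, as in [TV],
$$\|h\|_{S^0}\lesssim\|h(t_0)\|_2+\|Dh\|_{L^1L^2+L^2_tL^{6/5}_xL^2_y}. \tag{2}$$
We will also use
$$\|h\|_{L^\infty_y}\lesssim\|h\|_{L^2_y}^{1-1/(2\sigma)}\|h\|_{H^\sigma_y}^{1/(2\sigma)}\qquad(\sigma>1/2). \tag{3}$$
The case $\sigma=1$, Sobolev embedding in $x$ and Hölder's inequality give
$$\|h\|_Z^2\lesssim\|h\|_{\infty,6,2}\|h\|_{S^1}\lesssim\|h\|_{S^1}^2,\qquad \|abh\|_{1,2}\le\|a\|_Z\|b\|_Z\|h\|_{2,6,2}. \tag{4}$$
Suppose $h\in S^0$ and $|Dh|\le|a|^2|h|+|e|$, with $\|a\|_Z\le A$. Dividing time into intervals on which $\|a\|_Z$ is small, we get
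$$\|h\|_{S^0}+\|Dh\|_{1,2}\lesssim_A\|h(0)\|_2+\|e\|_{1,2}. \tag{5}$$

**The energy-space theorem.** Data of $H^1$ norm at most $A$ give global solutions of (1), and higher regularity persists. Moreover:

* For $Y=\mathbb T$, the atomic norm $\|u\|_{X^1(\mathbb R)}$ is at most $C(A)$ ([Z]; see also [L, §4.5]).
* For $Y=\mathbb R$, all $H^1$ Strichartz norms are at most $C(A)$ [RV]. Hence so is $\|F(u)\|_{L^1H^1}$.

In both cases $u$ and $\nabla u$ are bounded in $L^q_tL^r_xL^2_y$ whenever $2/q+3/r=3/2$ and $q>2$. By (3) and Sobolev embedding,
$$\|u\|_Z^2\lesssim\|u\|_{8,12,2}\|\langle\partial_y\rangle u\|_{8/3,4,2}\le C(A).$$
So (5) gives $\|u\|_{S^1(\mathbb R)}\le C(A)$ for smooth solutions.

**Lemma 4.** Let $u=\zeta+w$ solve (1) on a compact interval, with $\zeta,w$ smooth. Put
$$e_0=|u|^2\zeta-D\zeta,\qquad e_1=L_u\nabla\zeta-D\nabla\zeta.$$
If $\|w\|_{L^\infty H^1}+\|\zeta\|_Z+\|e_0\|_{1,2}+\|e_1\|_{1,2}\le A$, then
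$$\|w\|_{S^1}+\|u\|_Z+\|Dw\|_{L^1H^1}\le C(A).$$

*Proof.* We have $Dw=|u|^2w+e_0$ and $D\nabla w=L_u\nabla w+e_1$. Divide time into $O_{A,\eta}(1)$ intervals $J$ on which $\|\zeta\|_Z+\|e_0\|_{1,2}+\|e_1\|_{1,2}\le\eta$.

Let $\tilde w$ solve (1) and agree with $w$ at the left endpoint of $J$. Fix a small absolute constant $\eta_0$. Divide $J$ into $O_A(1)$ intervals on which
$$\|\tilde w\|_Z+\|\tilde w\|_{2,6,2}+\|\nabla\tilde w\|_{2,6,2}\le\eta_0.$$
On such an interval, with left endpoint $t_0$, the difference $g=w-\tilde w$ satisfies
$$\|g\|_{S^1}\lesssim\|g(t_0)\|_{H^1}+\eta+(\eta+\|g\|_{S^1})(\eta_0+\eta+\|g\|_{S^1})^2$$
by (2) and (4). For $\eta=\eta(A)$ small, continuity and induction give $\|g\|_{S^1(J)}\le1$. Sum over $J$ and use (4). ∎

For smooth $a,b$ we have
$$\tfrac{d}{dt}(\nabla a,\nabla b)=-(i\nabla Da,\nabla b)-(\nabla a,i\nabla Db). \tag{6}$$
If $u=\zeta+w$ solves (1), let $\mathcal E=\frac12\|\nabla w\|_2^2+\frac14\|u\|_4^4$. This is the conserved energy of $u$ plus $\frac12\|\nabla\zeta\|_2^2-(\nabla u,\nabla\zeta)$. Hence
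$$\mathcal E'=(iL_u\nabla u,\nabla\zeta)+(i\nabla D\zeta,\nabla w). \tag{7}$$

### Random estimates

For dyadic $M\ge2$, let $f_M$ be the sharp Fourier restriction of $f^\omega$ to $M/2<|(\xi,k)|\le M$. Let $f_1$ be its restriction to the unit ball. For dyadic $n$, let $u^n$ be the smooth global solution with data $\sum_{M\le n}f_M$.

**Lemma 5.** Let $f\in H^s$, $\epsilon>0$ and $q,r,p\in[2,\infty]$, with $\vartheta=\frac32-\frac2q-\frac3r>0$. Almost surely $f^\omega\in H^s$ and, for all $M$,
$$\|e^{it\Delta}f_M\|_{q,r,p}\le C_\omega M^{-s-K\vartheta+\epsilon}, \tag{8}$$
$$\sup_{t,y}\|e^{it\partial_y^2}f_M(\cdot,y)\|_{L^2_x}\le C_\omega M^{-s+\epsilon}\qquad(Y=\mathbb T). \tag{9}$$
The same holds if each $f_M$ is further restricted to a deterministic set of frequencies. On $\mathbb R^4$, (8) holds with $K=0$.

*Proof.* We have $\mathbb E\|f^\omega\|_{H^s}^2\lesssim\|f\|_{H^s}^2$. Write $f_M=\sum_\nu g_\nu h_\nu$ with deterministic pieces $h_\nu$, so that $\sum\|h_\nu\|_2^2\lesssim M^{-2s}$. Let $2/q+3/r_0=3/2$. The Bernstein and Strichartz inequalities give
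$$\|e^{it\Delta}h_\nu\|_{q,r,p}\lesssim M^{-K\vartheta}\|e^{it\Delta}h_\nu\|_{q,r_0,2}\lesssim M^{-K\vartheta}\|h_\nu\|_2.$$
For finite exponents, the Khintchine and Minkowski inequalities now give $\mathbb E\|e^{it\Delta}f_M\|_{q,r,p}\lesssim M^{-s-K\vartheta}$.

All space-time frequencies are $O(M^2)$. So Bernstein's inequality replaces infinite exponents by large finite ones, with a total loss of $M^{\epsilon/2}$. Multiply the expectations by $M^{s+K\vartheta-\epsilon}$ and sum over $M$ to obtain (8).

For (9), Khintchine's inequality bounds the expected $L^a(\mathbb T^2_{t,y};L^2_x)$ norm by $C_aM^{-s}$ for every finite $a$. Conclude in the same way. ∎

## 3. The Morawetz estimate

Let $\nu$ be the probability measure on $\mathbb R^3$ with density proportional to $e^{-|\eta|^2/2}1_{|\eta|\le1}$. We use two facts about the Brenier map $\nabla\varphi$ between smooth positive probability densities $e^{-V}$ and $e^{-W}$ on $\mathbb R^3$ with finite second moments.

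* It is a smooth diffeomorphism of $\mathbb R^3$ [CF, Theorem 1].
* If $\nabla^2V\le AI$ and $\nabla^2W\ge I$, then $\nabla^2\varphi\le\sqrt A\,I$. This is Caffarelli's contraction theorem, in the form stated in [CP].

**Lemma 6.** Let $\rho=e^{-V}$ be a probability density on $\mathbb R^3$, with $V\in C^\infty$ and $\nabla^2V$ bounded. There is a convex $\varphi$ with $\nabla^2\varphi\in L^\infty$, $|\nabla\varphi|\le1$ and $(\nabla\varphi)_\#\rho=\nu$ such that
$$\Delta\varphi\ge c\rho^{1/3},\qquad \int\rho\,\nabla^2V:\nabla^2\varphi\ge0. \tag{10}$$
The constant $c>0$ is absolute.

*Proof.* Fix a smooth convex $\Theta\ge0$ whose zero set is the closed unit ball. Take probability densities
$$\rho_n\propto\rho e^{-|x|^2/n},\qquad e^{-W_n}\propto e^{-|\eta|^2/2-n\Theta(\eta)}.$$
Their Brenier maps $\nabla\varphi_n$ are smooth diffeomorphisms and are uniformly Lipschitz. We first prove (10) for these, dropping the index $n$.

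Let $H=\nabla^2\varphi$. Then $\rho=e^{-W(\nabla\varphi)}\det H$, and $e^{-W}$ is bounded by an absolute constant. So $\Delta\varphi\ge3(\det H)^{1/3}\ge c\rho^{1/3}$.

Put $\mathcal Lg=H^{-1}:\nabla^2g-\nabla W(\nabla\varphi)\cdot\nabla g$. The cofactor matrix of $H$ is divergence free, so
$$\rho\mathcal Lg=\operatorname{div}(\rho H^{-1}\nabla g).$$
Differentiating $V=W(\nabla\varphi)-\log\det H$ twice gives
$$\nabla^2V=-\mathcal LH+H\,\nabla^2W(\nabla\varphi)\,H+\big[\operatorname{tr}(H^{-1}\partial_kH\,H^{-1}\partial_lH)\big]_{kl}.$$
The last two matrices are positive semidefinite; the last one is a Gram matrix. Hence, for real $\chi\in C_c^\infty$,
$$\int\chi^2\rho\,\nabla^2V:H\ \ge\ \sum_{k,l}\int\rho\,H^{-1}\nabla H_{kl}\cdot\nabla(\chi^2H_{kl})\ \ge\ -\int\rho|H|^2\,H^{-1}\nabla\chi\cdot\nabla\chi.$$
Take $\chi=\chi_0(\nabla\varphi/R)$, where $\chi_0\in C_c^\infty$ equals $1$ near $0$. Since $H$ is bounded, the right side is $O(R^{-2})$. Letting $R\to\infty$ proves (10) for the approximations.

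Now let $n\to\infty$. The targets are tight and $\rho_n\to\rho$ in $L^1$, so the uniform Lipschitz bound forces $\nabla\varphi_n(0)$ to stay bounded. Along a subsequence, $\nabla\varphi_n\to\nabla\varphi$ locally uniformly, and the Hessians converge weak-$*$ in $L^\infty$.

The limit pushes $\rho$ to $\nu$. Since $\rho>0$, it follows that $|\nabla\varphi|\le1$. Finally $\rho_n\nabla^2V_n\to\rho\nabla^2V$ in $L^1$, so both inequalities pass to the limit. ∎

Consider triples $(\rho,p,T)$ consisting of an integrable scalar field, vector field and symmetric matrix field on $\mathbb R^3$. Call a triple *admissible* if $\rho\ge0$, $T\ge0$, $\nabla\rho\in L^1$ and
$$\rho T\ge p\otimes p+\nabla\rho\otimes\nabla\rho.$$
By Cauchy–Schwarz, sums and positive averages of admissible triples are admissible. Define
$$[p]=\sup\Big\{\Big|\int p\cdot\nabla\varphi\Big|:\ \varphi\in C^1\text{ convex},\ |\nabla\varphi|\le1\Big\}\le\|p\|_1.$$

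**Proposition 7.** Let $\rho,p,T,P,G\in C([0,t_1];L^1(\mathbb R^3))$, with $(\rho,p,T)$ admissible and $P\ge0$. Suppose that, in distributions,
$$\partial_t\rho+\operatorname{div}p=0,\qquad \partial_tp+\operatorname{div}T-\nabla\Delta\rho+\nabla P=G.$$
Then, with $m=\int\rho\,dx$,
$$\iint\rho^{1/3}P\,dx\,dt\lesssim m^{1/3}\Big(\sup_t[p(t)]+\|G\|_{L^1_{t,x}}\Big).$$

*Proof.* **Regularization.** Assume $m>0$. Convolve every field with the probability density $\kappa\propto e^{-\langle x/\varepsilon\rangle}$. The hypotheses are preserved and the right side does not increase. By Fatou's lemma it suffices to treat the convolved fields.

Since $|\nabla^j\kappa|\lesssim_{\varepsilon,j}\kappa$, we now have
$$\rho>0,\qquad |\nabla^j\rho|\lesssim_{\varepsilon,j}\rho,\qquad |p|+|\nabla p|\lesssim_\varepsilon(\rho\operatorname{tr}T)^{1/2}.$$
So $V=-\log(\rho/m)$ has bounded Hessian. The velocity $b=p/\rho$ is $C^1$, and the acceleration $a=\partial_tb+b\cdot\nabla b$ satisfies
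$$\rho a=-\operatorname{div}\Big(T-\frac{p\otimes p}{\rho}-\nabla^2\rho\Big)-\nabla P+G\in C_tL^1_x.$$
By admissibility, the matrix in parentheses is at least $\nabla\rho\otimes\nabla\rho/\rho-\nabla^2\rho=\rho\nabla^2V$.

Let $\varphi_t$ be given by Lemma 6 for $\rho(t)/m$. Integration by parts and (10) give
$$\int\rho a\cdot\nabla\varphi_t\ \ge\ Q(t):=cm^{-1/3}\int\rho^{1/3}P-\|G(t)\|_1. \tag{11}$$
The function $Q$ is continuous.

**Trajectories.** The field $b$ is locally Lipschitz and $\iint\rho|b|<\infty$. By [AGS, Proposition 8.1.8], its flow $X_t$ exists on $[0,t_1]$ for almost every starting point and pushes $\rho(0)$ to $\rho(t)$.

Let $\mathbb E$ denote integration against $\rho(0)/m$. The function $\ddot X_t=a(t,X_t)$ is continuous in $t$ along almost every trajectory. Also $\mathbb E|\ddot X_t|=m^{-1}\|\rho a(t)\|_1$ is continuous. By Scheffé's lemma, $t\mapsto X_t-X_0$ is $C^2$ with values in $L^1(\rho(0))$.

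**Monotonicity.** Put $\eta_t=\nabla\varphi_t(X_t)$, which has law $\nu$ for every $t$. We claim that
$$\mathbb E\,(X_t-X_\tau)\cdot(\eta_t-\eta_\tau)\ge0. \tag{12}$$
Let $g=\varphi_t^*-\varphi_\tau^*$ be the difference of the Legendre transforms. It is finite $\nu$-almost everywhere. Since $X_t\in\partial\varphi_t^*(\eta_t)$, and likewise at time $\tau$,
$$(X_t-X_\tau)\cdot(\eta_t-\eta_\tau)\ge g(\eta_t)-g(\eta_\tau).$$
Let $g_l$ be $g$ truncated at $\pm l$. Then $g_l(\eta_t)-g_l(\eta_\tau)$ has mean zero. It is bounded above by the positive part of the left side, which is integrable. The reverse Fatou lemma proves (12).

**Summation.** Let $h=t_1/J$ and $d_j=(X_{(j+1)h}-X_{jh})/h$. Sum (12) over consecutive grid points, and sum by parts:
$$\sum_{j=1}^{J-1}\mathbb E\,(d_j-d_{j-1})\cdot\eta_{jh}\le\mathbb E\,d_{J-1}\cdot\eta_{t_1}-\mathbb E\,d_0\cdot\eta_0.$$
We have $d_j-d_{j-1}=h\ddot X_{jh}+o(h)$ in $L^1$, uniformly in $j$. Also $|\eta_t|\le1$ and $m\,\mathbb E\,\dot X_t\cdot\eta_t=\int p\cdot\nabla\varphi_t$. Multiply by $m$, use (11), and let $J\to\infty$. This gives $\int Q\le[p(0)]+[p(t_1)]$. ∎

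### Application to NLS

For $h(x,y)$ define
$$\rho[h]=\int|h|^2dy,\qquad p[h]=2\int\operatorname{Im}(\bar h\nabla_xh)\,dy,\qquad T[h]=4\int\operatorname{Re}(\nabla_xh\otimes\nabla_x\bar h)\,dy.$$
The triple $\mathbf Q[h]=(\rho[h],p[h],T[h])$ is admissible for $h\in H^1$. Put also
$$P[h]=\int|h|^4dy,\qquad \mathcal A[h]=\iint\rho[h]^{1/3}P[h]\,dx\,dt.$$

If $Dh=F(h)+e$, the local conservation laws, integrated in $y$, read
$$\begin{aligned}\partial_t\rho+\operatorname{div}p&=2\int\operatorname{Im}(\bar he)\,dy,\\ \partial_tp+\operatorname{div}T-\nabla\Delta\rho+\nabla P&=2\int\operatorname{Re}(e\nabla_x\bar h-\bar h\nabla_xe)\,dy.\end{aligned}\tag{13}$$
Free $H^1$ waves satisfy the same identities with $P$ and $e$ omitted.

We have $\int|h|^{4+j}dy\le P[h]\,\|h\|_{L^\infty_y}^j$. Apply (3) with $(j,\sigma)=(2,\frac34)$ and with $(j,\sigma)=(\frac32,\frac9{10})$. Both choices produce exactly the factor $\rho[h]^{1/3}$. Hölder's inequality in $x$ then gives
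$$\|F(h)\|_{2,6/5,2}^2=\|h\|^6_{6,18/5,6}\lesssim\mathcal A[h]\,\|h\|_{L^\infty H^{3/4}}^{4/3}, \tag{14}$$
$$\|h\|^{11/2}_{11/2,\,66/17,\,11/2}\lesssim\mathcal A[h]\,\|h\|_{L^\infty H^{9/10}}^{5/6}. \tag{15}$$
Hölder's inequality also gives
$$\|h\|_{4,4}^4\le\|F(h)\|_{2,6/5,2}\|h\|_{2,6,2}. \tag{16}$$

**Corollary 8.** Let $u$ be a smooth solution on a compact interval, with $\|u\|_{L^\infty H^{9/10}}\le B$ and $B\ge1$. With absolute constants, for all $\lambda\ge1$,
$$\|u\|_{S^0}+\|u\|_{4,4}+\|F(u)\|_{2,6/5,2}+\|F(u)\|_{1,3/2,1}\lesssim B^C, \tag{17}$$
$$\|u_{>\lambda}\|_{S^0}+\|u_{>\lambda}\|_{4,4}+\|F(u)_{>\lambda}\|_{2,6/5,2}\lesssim B^C\lambda^{-1/30}. \tag{18}$$

*Proof.* Let $\varphi$ be as in the definition of $[p]$. On each line in the $x_j$ direction, $\partial_j\varphi$ is monotone and bounded by $1$. It is therefore a superposition of a constant and of indicators of half-lines, with bounded total weight. These are bounded multipliers on $H^{1/4}(\mathbb R)$. Pairing $H^{1/4}$ with $H^{-1/4}$ gives $[p[u]]\lesssim\|u\|_{H^{3/4}}^2$.

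Proposition 7 now gives the estimate announced in the introduction, so $\mathcal A[u]\lesssim B^C$. Then (17) follows from (14), (2), (16) and
$$\|u\|_{3,9/2,3}^2\le\|u\|_{2,6,2}\|u\|_{6,18/5,6}.$$

By (3), $\|u_{>\lambda}\|_{\infty,2,\infty}\lesssim B\lambda^{-2/5}$. Together with (15), this gives
$$\|u_{>\lambda}\|_{6,18/5,6}\lesssim\|u\|_{11/2,\,66/17,\,11/2}^{11/12}\|u_{>\lambda}\|_{\infty,2,\infty}^{1/12}\lesssim B^C\lambda^{-1/30}.$$
Since $F(u)_{>\lambda}=(F(u)-F(u_{\le\lambda/10}))_{>\lambda}$, the last term in (18) has the stated bound. The other two follow from (2) and (16). ∎

## 4. Proof of Theorem 1

Here and in Section 5 we treat positive times. Negative times are identical.

Let $\sigma=\max(0,-s)$. The hypothesis says that $K/2>1-s+\sigma$. For dyadic $N<n$ and small $\epsilon>0$, put
$$u=u^n,\qquad v=e^{it\Delta}\sum_{N<M\le n}f_M,\qquad w=u-v,$$
$$m=N^{2\sigma+2\epsilon},\qquad E=N^{2-2s+2\epsilon},\qquad \Pi=\sqrt{mE}.$$
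Thus $1\le m\le E$.

Let $\theta$ be a small absolute constant. By Lemma 5, almost surely we can choose $N$ so large that, uniformly in $n$,
$$E^{1/2}\|v\|_{2,\infty}+m^{1/2}\|\nabla v\|_{2,\infty}+\|v\nabla v\|_{2,2}+\|v\|_{4,4}^2\le\theta^2. \tag{19}$$
Indeed, each term is $O_\omega(N^{1-s+\sigma-K/2+3\epsilon})$. For $v\nabla v$, expand dyadically and put the lower-frequency factor in $L^\infty L^2$ and the other in $L^2L^\infty$.

Lemma 5 also bounds $\|v\|_Z$ and $\|u(0)\|_4$ uniformly in $N$ and $n$. So we may also require $\|w(0)\|_2^2\le m/4$ and $\mathcal E(0)\le E/8$, where $\mathcal E$ is defined with $\zeta=v$.

Assume that on $[0,t_1]$
$$\|w\|_{\infty,2}^2\le m,\qquad \|\nabla w\|_{\infty,2}^2\le E,\qquad \|w\|_{4,4}^2\le\Pi/\theta. \tag{20}$$
We will improve all three bounds. With $\Sigma=\|w\|_{4,4}^2+\|v\|_{4,4}^2$, (19) and (20) give
$$\Sigma\|v\|_{2,\infty}\lesssim\theta m^{1/2},\qquad \Sigma\|\nabla v\|_{2,\infty}\lesssim\theta E^{1/2}. \tag{21}$$

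**Mass and energy.** We have $Dw=F(w)+e$, where $e=F(u)-F(w)$. By (21), $\|e\|_{1,2}\lesssim\theta m^{1/2}$. Thus $\|w(t)\|_2\le(\frac12+C\theta)m^{1/2}$. By (7),
$$\int|\mathcal E'|\lesssim\Sigma\|\nabla v\|_{2,\infty}E^{1/2}+\|u\nabla v\|_{2,2}^2\lesssim\theta E.$$
This improves the first two bounds in (20).

**The momentum source.** Pointwise,
$$|e||\nabla w|+|w||\nabla e|\lesssim(|w|^2+|v|^2)(|v||\nabla w|+|w||\nabla v|).$$
By (21), the momentum source in (13) has $L^1_{t,x}$ norm $O(\Pi)$.

**Factoring the mass source.** Proposition 7 needs exact mass conservation, so we will cancel the mass source by adding free waves. We claim that
$$\operatorname{Im}(\bar we)=|u|^2\operatorname{Im}(\bar wv)=\sum_ja_jb_j,$$
where $a_j,b_j$ are real and the pairs $q_j=(a_j,b_j)$ satisfy
$$\int\sum_j\|q_j\|_2^2\,dt\lesssim m,\qquad \int\sum_j\|q_j\|_2\|\nabla q_j\|_2\,dt\lesssim\Pi,\qquad \int\sum_j\|q_j\|_{H^1}^2dt<\infty. \tag{22}$$
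One pair is $(|u|^2-|w|^2,\ \operatorname{Im}(\bar wv))$. Its $L^2H^1$ norm is $O(1)$, by (19) and (20).

It remains to factor $|w|^2\operatorname{Im}(\bar wv)$. We may assume $v\not\equiv0$, so that $\mu(t)=\|v(t)\|_\infty$ is positive and continuous. Choose a real $\chi\in C_c^\infty((\frac12,2))$ with $\sum_{\lambda\in2^{\mathbb Z}}\chi(r/\lambda)^2=1$ for $r>0$. Set
$$a_\lambda=(\mu/\lambda)^{1/2}\chi(|w|/\lambda)|w|^2,\qquad b_\lambda=(\lambda/\mu)^{1/2}\chi(|w|/\lambda)\operatorname{Im}(\bar wv).$$
These are supported where $\lambda/2<|w|<2\lambda$, and there
$$|q_\lambda|\lesssim\mu^{1/2}\lambda^{3/2},\qquad |\nabla q_\lambda|\lesssim\mu^{1/2}\lambda^{1/2}|\nabla w|+\mu^{-1/2}\lambda^{3/2}|\nabla v|.$$
By Cauchy–Schwarz in $\lambda$,
$$\sum_\lambda\|q_\lambda\|_2^2\lesssim\mu\|w\|_3^3,\qquad \sum_\lambda\|q_\lambda\|_2\|\nabla q_\lambda\|_2\lesssim\mu\|w\|_4^2\|\nabla w\|_2+\|\nabla v\|_\infty\|w\|_3^3.$$
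Since $\|w\|_3^3\le\|w\|_4^2\|w\|_2$, (21) gives the first two bounds in (22). The third follows from the smoothness of $v,w$ on $[0,t_1]$.

**Applying Proposition 7.** Put $h_j^\pm=(a_j\pm b_j)/\sqrt2$, so that $2a_jb_j=(h_j^+)^2-(h_j^-)^2$. Consider the triple
$$\mathbf Q[w(t)]+\sum_j\int_t^{t_1}\mathbf Q[e^{i(t-\tau)\Delta}h_j^+(\tau)]\,d\tau+\sum_j\int_0^t\mathbf Q[e^{i(t-\tau)\Delta}h_j^-(\tau)]\,d\tau.$$
It is admissible, and by (22) it is continuous in $L^1$.

Differentiating the limits of integration cancels the mass source in (13) exactly. It creates no momentum source, because the $h_j^\pm$ are real. By (22), the total mass is $O(m)$ and the momentum has $L^1$ norm $O(\Pi)$.

The density of this triple dominates $\rho[w]$. So Proposition 7, with $P=P[w]$, gives $\mathcal A[w]\lesssim m^{1/3}\Pi$.

Since $\|w\|_{H^{3/4}}^{4/3}\lesssim m^{1/6}E^{1/2}$, (14) gives $\|F(w)\|_{2,6/5,2}\lesssim\Pi$. Then (2) gives $\|w\|_{S^0}\lesssim\Pi$, and (16) gives $\|w\|_{4,4}^2\lesssim\Pi$. These constants are absolute, so the third bound in (20) improves for small $\theta$. By continuity, (20) holds for all times.

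**Passage to the limit.** Apply Lemma 4 with $\zeta=v$. Its hypotheses follow from (20), (21) and the bound on $\|v\|_Z$. Since $Dw=F(u)$, we obtain
$$\sup_n\big(\|u^n\|_Z+\|u^n\|_{4,4}+\|F(u^n)\|_{L^1H^1}\big)<\infty.$$
Write $v^n,w^n$ for $v,w$. The sequence $v^n$ converges in $L^2L^\infty$, and
$$|D(w^n-w^{n'})|\lesssim(|u^n|^2+|u^{n'}|^2)(|w^n-w^{n'}|+|v^n-v^{n'}|).$$
By (5), $w^n$ converges in $S^0$ and $F(u^n)$ converges in $L^1L^2$. The limit $u$ is a solution with data $f^\omega$. By Fatou's lemma $F(u)\in L^1(\mathbb R;H^1)$, and Duhamel's formula gives (S). ∎

## 5. Proofs of Theorem 2(a), (b) and Theorem 3

Choose absolute constants $1\gg\beta\gg\alpha\gg\gamma\gg\delta>0$, each sufficiently small in terms of the preceding ones. Put $s_0=1-\delta$. At frequency $M$ we use the scales
$$\Gamma=M^\gamma,\qquad R=M^\alpha,\qquad \Lambda=M^\beta.$$
Constants $C$ in exponents are absolute and independent of these choices. We can therefore arrange that
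$$\Lambda^CM^{-1/30}+R^6\Lambda^{-1/30}+\Gamma^CR^{-1/2}\lesssim M^{-\gamma},\qquad C\delta\le\gamma/200. \tag{23}$$

Let $Y=\mathbb T$ and $s>s_0$. Split $f_M=f_M'+f_M''$, where $f_M''$ is the restriction to $|\xi|\le R$. Fix $\omega$ for which the finitely many instances of Lemma 5 used below hold. Their right sides are $O(M^{-1+\delta})$. Implicit constants may depend on $f$ and $\omega$, but not on $M,N,n,t_1$.

Let $N$ be large and $u=u^n$. For $N<M\le n$ define
$$v_M=e^{it\Delta}f_M',\qquad V_M=\rho[u_{\le\Gamma}],\qquad Dz_M=2V_Mz_M,\quad z_M(0)=f_M''.$$
Put $\zeta_M=v_M+z_M$, $\zeta=\sum_M\zeta_M$ and $w=u-\zeta$. Since $V_M$ is independent of $y$, the function $z_M$ has only $y$-frequencies $M/4\le|k|\le M$.

Assume that on $[0,t_1]$
$$\|u\|_{L^\infty H^{9/10}}+\|u\|_{\infty,6,2}\le N^{2\delta}. \tag{24}$$
Corollary 8 then applies, with $B^C\le M^{C\delta}$. By (17), Bernstein's inequality and the equation, for $\lambda\in\{\Gamma,\Lambda\}$ and $j\le3$,
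$$\|\nabla^ju_{\le\lambda}\|_{L^2L^\infty\cap L^\infty L^\infty}+\|\nabla^j\partial_tu_{\le\lambda}\|_{2,\infty}+\|Du_{\le\lambda}\|_{1,2}\lesssim\lambda^C. \tag{25}$$

### Step 1. Waves that move in $x$

We use Bourgain's bilinear estimate (see [KV]). If $a,b\in L^2(\mathbb R^d)$ have frequencies $|\xi|\lesssim\Gamma$ and $|\xi|\ge R\gg\Gamma$ respectively, then
$$\|e^{it\Delta}a\ e^{it\Delta}b\|_{L^2_{t,x}}\lesssim\Gamma^{(d-1)/2}R^{-1/2}\|a\|_2\|b\|_2.$$
Apply this with $d=3$ to each pair of Fourier modes in $y$. Sum in $\ell^2$, using Bernstein's inequality in $y$ for the low-frequency factor. Duhamel's formula for $u_{\le\Gamma}$ and (25) then give
$$\|u_{\le\Gamma}\nabla v_M\|_{2,2}\lesssim\Gamma^CR^{-1/2}M^\delta.$$
By (18), (23) and (25),
$$\||u|^2\nabla v_M\|_{1,2}\lesssim\|u_{>\Gamma}\|_{4,4}^2\|\nabla v_M\|_{2,\infty}+\|u_{\le\Gamma}\|_{2,\infty}\|u_{\le\Gamma}\nabla v_M\|_{2,2}\lesssim M^{-\gamma/40}. \tag{26}$$

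### Step 2. Bounds for $z_M$

Write $z=z_M$ and $V=V_M$. We prove
$$\|\nabla_x^jz\|_{\infty,2}\lesssim R^j\|f_M''\|_2\lesssim R^jM^{-1+\delta}\qquad(j\le3), \tag{27}$$
$$\|z\|_{2,\infty}+\|\nabla_xz\|_{2,\infty}\lesssim R^6M^{-1+C\delta}, \tag{28}$$
$$\|z\|_{S^0}+\|Dz\|_{2,6/5,2}\lesssim M^{-1+C\delta},\qquad \|z\|_{S^1}\lesssim M^{C\delta}. \tag{29}$$
In each of these norms, applying $\partial_y^{\pm1}$ multiplies the bound by $O(M^{\pm1})$.

Let $U(t)$ be the unitary propagator of $i\partial_t+\Delta_x-2V$ on $L^2(\mathbb R^3)$. By (25), $\|V\|_{L^1W^{3,\infty}}\lesssim\Gamma^C\lesssim R$. Differentiate the equation and induct on $j$. For $g$ with frequencies $|\xi|\le R$ this gives
$$\|U(t)g\|_{H^j}\lesssim R^j\|g\|_2\qquad(j\le3),$$
which proves (27).

Fix $(t,y)$ and put $g=e^{it\partial_y^2}f_M''(\cdot,y)$. By (9), $\|g\|_2\lesssim M^{-1+\delta}$, uniformly in $(t,y)$. Since $V$ is independent of $y$,
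$$z(t,\cdot,y)=U(t)g=e^{it\Delta}f_M''(\cdot,y)-2i\int_0^te^{i(t-\tau)\Delta_x}V(\tau)U(\tau)g\,d\tau.$$
Use the dispersive bound
$$\|e^{it\Delta_x}h\|_{W^{1,\infty}}\lesssim\langle t\rangle^{-3/2}(\|h\|_{W^{1,1}}+\|h\|_{H^3}).$$
It bounds the integrand in $W^{1,\infty}_x$ by a constant times
$$\langle t-\tau\rangle^{-3/2}R^6M^{-1+\delta}\|V(\tau)\|_2.$$
We have $\|V\|_{2,2}\lesssim\|u\|_{4,4}^2\lesssim M^{C\delta}$. So Young's inequality and (8) prove (28).

Finally, $\|V\|_{2,3}\lesssim\|u\|_{\infty,6,2}\|u\|_{2,6,2}\lesssim M^{C\delta}$. With (27) this gives $\|\nabla_x^jDz\|_{2,6/5,2}\lesssim R^jM^{-1+C\delta}$ for $j=0,1$. Now (2) proves (29).

### Step 3. Correctors

Let $\ell=u_{\le\Lambda}$, $\tilde V=|\ell|^2-\rho[\ell]$ and $\Phi=\partial_y^{-1}\tilde V$. Here $\partial_y^{-1}$ is the mean-zero antiderivative. Define
$$c_M=\Phi\,\partial_y^{-1}z,\qquad c_M'=\tfrac12\ell^2\partial_y^{-2}\bar z.$$
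Both have $y$-frequencies $|k|\sim M$. Using $D\bar z=2\Delta\bar z-2V\bar z$, we compute
$$Dc_M=2\tilde Vz+r,\qquad Dc_M'=\ell^2\bar z+r',$$
where
$$r=(D\Phi+2V\Phi+2\nabla_x\Phi\cdot\nabla_x)\,\partial_y^{-1}z,$$
$$r'=\big(\tfrac12D(\ell^2)+\nabla(\ell^2)\cdot\nabla+\ell^2(\Delta_x-V)\big)\,\partial_y^{-2}\bar z.$$

By (25), all coefficients in $r,r'$ have $L^1W^{1,\infty}$ norm $O(\Lambda^C)$. The functions $\Phi$ and $\ell^2$ are also $O(\Lambda^C)$ in $L^2W^{2,\infty}\cap L^\infty W^{2,\infty}$. Every term of $c_M,c_M',r,r'$ retains at least one $\partial_y^{-1}$ on $z$. Hence (27)–(29) give, for $c\in\{c_M,c_M'\}$,
$$\|r\|_{L^1H^1}+\|r'\|_{L^1H^1}+\|c\|_{S^1}+\|c\|_{L^2W^{1,\infty}}\lesssim\Lambda^CM^{-1},\qquad \|\Delta c\|_{2,6,2}\lesssim\Lambda^C. \tag{30}$$
For the last bound, put the coefficient in $L^2W^{2,\infty}$ and use (27) with $H^1_x\subset L^6_x$.

Define
$$\mathcal R_M=2|u|^2\nabla\zeta_M-\nabla D\zeta_M-\nabla Dc_M,\qquad \mathcal R_M'=u^2\nabla\bar\zeta_M-\nabla Dc_M'.$$
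We claim that
$$\|\mathcal R_M\|_{1,2}+\|\mathcal R_M'\|_{1,2}\lesssim M^{-\gamma/40}. \tag{31}$$
The terms containing $v_M$ are covered by (26). What remains of $\mathcal R_M$ and $\mathcal R_M'$ is, respectively,
$$2(|u|^2-|\ell|^2)\nabla z+2(\rho[\ell]-V)\nabla z-2z\nabla(V+\tilde V)-\nabla r,$$
$$(u^2-\ell^2)\nabla\bar z-\bar z\nabla(\ell^2)-\nabla r'.$$
The first term in each line is bounded in $L^1L^2$ by
$$C\|u\|_{4,4}\|u_{>\Lambda}\|_{4,4}\|\nabla z\|_{2,\infty}\lesssim\Lambda^{-1/30}R^6M^{C\delta}.$$
The term containing $\rho[\ell]-V$ is bounded by
$$C\|u\|_{\infty,6,2}\big(\|u_{>\Gamma}\|_{S^0}+\|u_{>\Lambda}\|_{S^0}\big)\|\nabla z\|_{2,6,2}\lesssim\Gamma^{-1/30}M^{C\delta}.$$
All other terms are $O(\Lambda^CM^{-1})$. By (23), this proves (31).

### Step 4. The energy bound

The real bilinear form $(i|u|^2a,b)$ is antisymmetric, and $(iu^2\bar a,b)$ is symmetric. Put
$$w^{(M)}=w+\zeta_M+2\sum_{N<M'<M}\zeta_{M'}.$$
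Then (7) becomes
$$\mathcal E'=\sum_M\Big[-\big(i\mathcal R_M+i\nabla Dc_M,\nabla w\big)+\big(i\mathcal R_M'+i\nabla Dc_M',\nabla w^{(M)}\big)\Big].$$

Let $W=\|\nabla w\|_{\infty,2}$. By (27), $\|\nabla w^{(M)}\|_{\infty,2}\lesssim W+M^\delta$. After integration in time, the terms with $\mathcal R_M,\mathcal R_M'$ contribute $O(M^{-\gamma/40}(W+M^\delta))$.

For the other terms, take $c=c_M$ and $g=w$, or $c=c_M'$ and $g=w^{(M)}$. By (6),
$$\Big|\int_0^t(i\nabla Dc,\nabla g)\Big|\le2\|\nabla c\|_{\infty,2}\|\nabla g\|_{\infty,2}+\Big|\int_0^t(\Delta c,iDg)\Big|.$$
Here $Dg=F(u)+\sum_{M'}\epsilon_{M'}Dz_{M'}$ with $\epsilon_{M'}\in\{0,\pm1\}$. Because $c$ has $y$-frequencies $|k|\sim M$, only $F(u)_{>M/100}$ and the terms with $M'\sim M$ contribute. By (18), (29) and (30), the right side is at most a constant times
$$\Lambda^CM^{-1}(W+M^\delta)+\Lambda^CM^{-1/30}.$$

All these bounds are summable in $M$. Also $\mathcal E(0)\lesssim N^{2\delta}$. Therefore $W^2\lesssim N^{2\delta}+W$, and so $W\lesssim N^\delta$.

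Mass conservation and (27) give $\|w\|_{\infty,2}\lesssim1$. By (8) and (27),
$$\|\zeta_M\|_{L^\infty H^{9/10}}+\|\zeta_M\|_{\infty,6,2}\lesssim M^{-1/10+\delta}+RM^{-1+\delta}.$$
So the left side of (24) is $O(N^\delta)$. The same bound holds at $t=0$. For $N=N(\omega)$ large, continuity shows that (24) holds for all times and all $n$.

We now fix this $N$ and allow constants to depend on it.

### Step 5. Proof of Theorem 2(a)

Apply Lemma 4 with
$$\tilde\zeta=\sum_M(\zeta_M+c_M+c_M').$$
Its hypotheses hold uniformly in $n$:

* $u-\tilde\zeta$ is bounded in $L^\infty H^1$, by Step 4 and (30).
* $\tilde\zeta$ is bounded in $Z$. Use (8) for $v_M$ and (30) for the correctors. For $z_M$, (4), (27) and (29) give $\|z_M\|_Z^2\lesssim RM^{-1+C\delta}$.
* The $M$th term of $e_0$ is $O(\Lambda^CM^{-1})$ in $L^1L^2$. Multiplication by $|u|^2$ is handled by (17) and the $L^2L^\infty$ bounds. The terms $Dz_M,Dc_M,Dc_M'$ are handled by (25), (27) and (30).
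* $e_1=\sum_M\big(\mathcal R_M+\mathcal R_M'+L_u\nabla(c_M+c_M')\big)$ is bounded in $L^1L^2$, by (17), (30) and (31).

Therefore
$$\sup_n\big(\|u^n\|_Z+\|u^n-\tilde\zeta\|_{S^1}\big)<\infty. \tag{32}$$
The initial data converge in $L^2$. By (5), $u^n$ converges in $S^0$ and $F(u^n)$ converges in $L^1L^2$. The limit is a global solution that scatters in $L^2$.

By (27), $\|v_M\|_{L^\infty H^a}+\|z_M\|_{L^\infty H^a}\lesssim M^a\|f_M\|_2$ for $0\le a\le1$. Each of the families $(v_M)$ and $(z_M)$ has boundedly overlapping Fourier supports. Since $f^\omega\in H^s$ and $w$ is bounded in $H^1$,
$$\sup_{n,t}\|u^n_{>\lambda}(t)\|_{H^s}\to0\qquad(\lambda\to\infty).$$
This upgrades continuity and scattering from $L^2$ to $H^s$. ∎

### Proof of Theorem 2(b)

Interpolation and (3) give $\|h\|_{8/3,4}\lesssim\|h\|_{S^0}^{3/4}\|h\|_{S^1}^{1/4}$. By (2) and (29), $\|\zeta_M\|_{8/3,4}\lesssim M^{-3/4+C\delta}$. Together with (30) and (32), this shows that $\sup_n\|u^n\|_{8/3,4}<\infty$.

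Let $v^n=e^{it\Delta}u^n(0)$. If $K>1-s$, then (8) with $\vartheta=1$ bounds $v^n$ uniformly in $L^4W^{1,\infty}$. Hence $|u^n|^2(|v^n|+|\nabla v^n|)$ is bounded in $L^1L^2$.

Apply (5) to $u^n-v^n$ and to its gradient. It follows that $F(u^n)$ is bounded in $L^1H^1$. So $F(u)\in L^1H^1$, which gives (S). ∎

### Proof of Theorem 3

For $Y=\mathbb R$, take $f_M'=f_M$ and $z_M=c_M=c_M'=0$. The bilinear estimate with $d=4$ and high frequency $M/2$ gives (26). In this case (31) is just (26), so Steps 2 and 3 are not needed.

Steps 4 and 5 apply unchanged. Now $Dw=F(u^n)$, so Lemma 4 bounds $F(u^n)$ in $L^1H^1$. This gives (S). ∎

## 6. Sharpness: proof of Theorem 2(c)

Choose a randomization of order $K$ with $\psi_{0k}=1$ on $|\xi|<\frac12\max(1,|k|)^{-K}$. For $K=0$, the partition into unit cubes will do.

Take $\phi$ with $\|\phi\|_2=1$ and $0\le\hat\phi\in C_c^\infty(\{|\xi|<\frac12\})$. For $k\in\{16^j:j\ge1\}$ put $L=k^K$ and $\phi_k(x)=L^{-3/2}\phi(x/L)$. For small $\epsilon>0$ let
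$$f=f^0(x)+\sum_kk^{-s-\epsilon}\phi_k(x)e^{iky},\qquad \widehat{f^0}(\xi)=|\xi|^{-3/2+\epsilon}1_{|\xi|<1/2}.$$
Then $f\in H^s$. Randomization multiplies $f^0$ by $g_{00}$ and the $k$th summand by $g_{0k}$. Almost surely $g_{00}\neq0$, and $|g_{0k}|\ge1$ for infinitely many of these $k$.

Let $k$ be large, $M=2k$ and $n\ge M$. Use the notation of Section 5. Up to an error $O(k^{-1})$ in $L^\infty L^2$, the $k$th Fourier mode of $u^n$ equals
$$z_M=g_{0k}k^{-s-\epsilon}e^{iky-ik^2t}U(t)\phi_k.$$
Put $\Psi(t)=e^{it\Delta_x}\phi_k$ and $d=\sup_{t\ge0}\|U(t)\phi_k-\Psi(t)\|_2$. We bound $d$ from below, with constants independent of $k$ and $n$.

With the complex inner product,
$$\tfrac{d}{dt}\langle U(t)\phi_k,\Psi(t)\rangle=-2i\int V_M\,(U(t)\phi_k)\,\bar\Psi\,dx.$$
By (17), $\|V_M\Psi\|_{1,2}\le\|V_M\|_{1,3}\|\Psi\|_{\infty,6}\lesssim1$. Therefore
$$2\int_0^\infty\!\!\int V_M|\Psi|^2\,dx\,dt\le d+2d\,\|V_M\Psi\|_{1,2}\lesssim d. \tag{33}$$

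Regard $\Psi$ as a function on $\mathbb R^3\times\mathbb T$ that is independent of $y$. We claim that, for some $\tau_0=\tau_0(\omega)\in(0,1)$,
$$|\langle u^n(t),\Psi(t)\rangle|\gtrsim L^{-\epsilon}\qquad(0\le t\le\tau_0L^2). \tag{34}$$
At $t=0$ the left side is a fixed positive multiple of $|g_{00}|L^{-\epsilon}$. We bound its change using (17).

* If $K>0$, the change is at most $\|F(u^n)\|_{1,3/2,1}\|\Psi\|_{\infty,3}\lesssim L^{-1/2}$. This is negligible for large $k$.
* If $K=0$, the change is at most $\|F(u^n)\|_{2,6/5,2}\|\Psi\|_{L^2([0,\tau_0];L^6)}\lesssim\tau_0^{1/2}$. This is negligible for small $\tau_0$.

This proves (34).

On the same time interval, $\|\Psi(t)\|_1\lesssim L^{3/2}$. Since $\Psi$ has frequencies below $1$,
$$|\langle u^n,\Psi\rangle|\le\int V_M^{1/2}|\Psi|\,dx\le\Big(\int V_M|\Psi|^2\Big)^{1/4}\Big(\int V_M\Big)^{1/4}\|\Psi\|_1^{1/2}.$$
So (34) and mass conservation give $\int V_M|\Psi|^2dx\gtrsim L^{-3-4\epsilon}$ on that interval. By (33), $d\gtrsim L^{-1-4\epsilon}$.

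Let $n\to\infty$ in the $k$th Fourier mode, using convergence in $L^\infty L^2$. We obtain
$$\sup_{t\ge0}\|u(t)-e^{it\Delta}f^\omega\|_{H^1}\ge c_\omega|g_{0k}|\,k^{1-s-\epsilon-K(1+4\epsilon)}-C_\omega.$$
If $K<1-s$ and $\epsilon$ is small, the right side is almost surely unbounded in $k$. ∎
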